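# Hamilton decompositions of complete uniform hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $k$ and all sufficiently large $n$, the complete $k$-uniform hypergraph decomposes into tight Hamilton cycles if and only if $n\mid\binom nk$. This is the Bailey–Stevens conjecture for large $n$. We deduce the conjecture of Kühn and Osthus on decompositions into Hamilton $\ell$-cycles, and the Baranyai–Katona wreath conjecture for $n\ge n_0(k)$. The decomposition theorem holds for all regular quasirandom hypergraphs of positive density.

## 1. Introduction

A *$k$-graph* is a $k$-uniform hypergraph, identified with its edge set, and $K_n^{(k)}$ is the complete one on $n$ vertices. A *window* of a linear or cyclic sequence of distinct vertices is a set of $k$ consecutive vertices. The windows of a cyclic sequence form a *tight cycle*, which is *Hamilton* if it uses all $n$ vertices. If $0\le\ell<k$ and $s=k-\ell$ divides $n$, then taking every $s$-th window of a tight Hamilton cycle gives a *Hamilton $\ell$-cycle*, with $n/s$ edges.

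Walecki's theorem says that $K_n$ decomposes into Hamilton cycles for odd $n$. Three conjectures extend it to hypergraphs.

- **Bailey–Stevens [1].** If $n\mid\binom nk$, then $K_n^{(k)}$ decomposes into tight Hamilton cycles.
- **Kühn–Osthus [14].** If $1\le\ell<k$, $n$ is sufficiently large, $(k-\ell)\mid n$ and $\frac n{k-\ell}\mid\binom nk$, then $K_n^{(k)}$ decomposes into Hamilton $\ell$-cycles.
- **Baranyai–Katona (see [3, 17]).** $K_n^{(k)}$ decomposes into *wreaths*, that is, copies of the $k$-graph $\{\{ik+1,\dots,ik+k\}:i\in\mathbb Z_n\}$ on $\mathbb Z_n$.

### Previous results

When $k\mid n$, the wreath conjecture is Baranyai's theorem on perfect matchings. Tight Hamilton decompositions were constructed for various small parameters by Bailey and Stevens [1] and Meszka and Rosa [15]. Schroeder [18] proved a $k$-partite analogue.

The general results for $\ell\ge1$ and $k\ge3$ were approximate, covering all but $o(n^k)$ edges. They are due to Frieze, Krivelevich and Loh [9], Frieze and Krivelevich [8], Bal and Frieze [2], Ehard and Joos [7], and Joos, Kühn and Schülke [13]. The last of these applies to regular $k$-graphs of minimum codegree $(1/2+o(1))n$. Under the same hypothesis, and with $k\mid n$, Cheng, Glock and Lane [4] recently obtained exact decompositions into perfect matchings. They list the Bailey–Stevens conjecture as open.

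For the much less rigid Berge cycles, exact decompositions were obtained by Kühn and Osthus [14] and, for arbitrary lengths, by Javadi, Khodadadpour and Omidi [11].

### New results

Let $G$ be a $k$-graph on $V=\{1,\dots,n\}$. It is *regular* if all vertices of $V$ have the same degree. For a $(k-1)$-set $S$, put $N_G(S)=\{v:S\cup\{v\}\in G\}$. Call $G$ *$(d,\varepsilon)$-typical into $W\subseteq V$* if
$$|W\cap N_G(S_1)\cap\dots\cap N_G(S_j)|=(d^j\pm\varepsilon)|W|$$
for all $j\le1/\varepsilon$ and all distinct $(k-1)$-sets $S_1,\dots,S_j\subseteq V$. We omit "into $W$" when $W=V$.

**Theorem 1.** *For every $k\ge3$ and $d\in(0,1]$ there are $\varepsilon>0$ and $n_0$ such that the following holds. Let $G$ be a regular $(d,\varepsilon)$-typical $k$-graph on $n\ge n_0$ vertices, and let $0\le\ell<k$. If $k-\ell$ divides $n$ and $n/(k-\ell)$ divides $|G|$, then $G$ decomposes into Hamilton $\ell$-cycles.*

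The divisibility conditions are necessary. The case $d=1$ includes every regular $k$-graph of minimum codegree at least $(1-\varepsilon^2)n$.

**Corollary 2.** *The Kühn–Osthus conjecture is true. For every $k\ge2$ and $n\ge n_0(k)$, the Bailey–Stevens and wreath conjectures hold, and $K_n^{(k)}$ contains $\lfloor\binom nk/n\rfloor$ edge-disjoint tight Hamilton cycles.*

We do not settle the latter two conjectures for $n<n_0(k)$.

### Method

The key idea of [11], following [14], is to fix a skeleton of the desired cycles first, and then to fill its slots by a bipartite perfect matching. There the matching assigns hyperedges. The edges of a tight cycle overlap too much for that, so we match *vertices* to slots instead.

We use this idea twice. In Section 3, a skeleton omitting every $k$-th vertex is completed by Hall's theorem. In Section 5, we build a fixed skeleton of many Hamilton cycles into which prescribed short cycles can be spliced. Splicing changes which Hamilton cycles visit a vertex $v$, and one perfect matching for each $v$ repairs this.

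The overall plan, a random reserve with an absorber for all its possible leftovers, follows the refined absorption of Delcourt and Postle [5]. Lemma 7 is modelled on their refiners and fake edges. The approximate decomposition in Section 6 follows the approach of [13].

## 2. Conventions and tools

Fix $k\ge3$; all constants may depend on $k$. We write $a\ll b$ if $a>0$ is sufficiently small in terms of $b$. In every statement, $n$ is sufficiently large in terms of all constants. Asymptotic notation and "whp" (with high probability) refer to $n\to\infty$.

Write $d_G(v)$ for the vertex degree and $\Delta(G)=\max_S|N_G(S)|$. A $k$-graph is *divisible* if all vertex degrees are multiples of $k$. It is *balanced* if it is divisible and regular on $V$. Cycles are tight unless stated otherwise.

An indexed family of sets is *$\gamma$-sparse* if every $S\subseteq V$ with $0\le|S|\le k-1$ lies in at most $\gamma n^{k-|S|}$ members. Members may repeat and may have elements outside $V$. A $k$-graph $F$ on $V$ with $\Delta(F)\le\gamma n$ is $\gamma$-sparse.

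If $G$ is $(d,\varepsilon)$-typical and $\varepsilon\le\eta\le1/2$, then the definition gives
$$\Delta(F)\le\eta^2n,\quad |V\setminus W|\le\eta^2n\quad\Longrightarrow\quad G\setminus F\text{ is }(d,2\eta)\text{-typical into }W.\tag{1}$$

We use Chernoff's bounds, and the bounded differences inequality for independent variables and for random permutations. We also use
$$\Pr(Z\ge2\mu)\le e^{-\mu/(3b)}\tag{2}$$
in two settings:

- $Z$ is a sum of successively revealed $[0,b]$-valued variables whose conditional expectations always sum to at most $\mu$.
- $b=1$, and $Z$ counts events $E_i$ with $\Pr(\bigcap_{i\in I}E_i)\le\prod_{i\in I}q_i$ for all $I$, where $\sum_iq_i\le\mu$.

In both, $\mathbb E\,2^{Z/b}\le e^{\mu/b}$, and (2) follows from Markov's inequality.

We quote four results.

**Theorem A** (Glock, Kühn, Lo and Osthus [10, Theorem 1.1]). *There is $\delta>0$ such that, for large $m$, every divisible $k$-graph on $m$ vertices with minimum codegree at least $(1-\delta)m$ and a multiple of $2k$ edges decomposes into cycles of length $2k$.*

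This is their theorem on $F$-decompositions with density $1$, where $F$ is the cycle of length $2k$. There are no further divisibility conditions: for $2\le i<k$, an $i$-subset of a window that contains its first and last vertices lies in exactly one edge of $F$.

**Theorem B** (Joos and Kühn [12, Theorem 1.4]). *Let $1/m\ll\eta$. Suppose any two $(k-1)$-sets have at least $\eta n$ common neighbours in $G$. Then the cycles of length $m$ in $G$ can be given nonnegative weights of size $O(n^{k-m})$ so that the cycles through each edge have total weight $1$.*

**Theorem C** (Ehard, Glock and Joos [6, Theorem 1.2]). *Fix positive integers $r,a$. Let an $r$-uniform hypergraph, with repeated edges allowed, have at most $n^a$ edges $h$, with weights $x(h)\ge0$. Suppose each vertex has weighted degree at most $1$, and each pair has weighted codegree at most $n^{-1/2}$. Take at most $n^a$ functions $f$ from the edges to $[0,2]$, each with $\sum_hx(h)f(h)\ge n^{1/2}$. Then some matching $M$ satisfies*
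$$\sum_{h\in M}f(h)=(1+o(1))\sum_hx(h)f(h)\quad\text{for all these }f.$$

The theorem in [6] is unweighted. It assumes degrees at most $D$, codegrees at most $D^{1-\delta}$ and $\sum f\ge D^{1+\delta}\max f$, and gives $\sum_Mf=(1+o(1))\sum f/D$. To obtain Theorem C, take $D=n^{a+1}$ and $\delta=1/(3a+3)$, and replace $h$ by $\lfloor Dx(h)\rfloor$ copies, each with a private extra vertex.

**Theorem D** (Montgomery [16, Lemma 2.8]). *For every $h\ge h_0$ there is a bipartite graph of maximum degree at most $100$ with parts $\Sigma$ and $Y\sqcup Z$, where $|\Sigma|=3h$ and $|Y|=|Z|=2h$, in which $\Sigma$ has a perfect matching with $Y\cup Z'$ for every $h$-subset $Z'\subseteq Z$.*

## 3. Completing a skeleton by a matching

A *path* is a nonempty sequence of distinct vertices. Its two *ends* are the sets of its first $k-1$ and last $k-1$ vertices. For a shorter path, both ends are its whole vertex set. A *path system* is a nonempty set of vertex-disjoint paths. Its *free set* consists of the vertices of $V$ that it does not use.

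A *completion in $R$* of a path system is a cyclic ordering of $V$ in which each path is a segment, and every window not contained in one of the paths is an edge of $R$. These windows are the *new edges*. The windows of the given paths need not belong to $R$.

**Lemma 3.** *For $p\in(0,1]$ there is $K$ such that the following holds for $\xi\ll p$ and $\beta>0$. Let $\mathcal P$ have free set $W$, where $w=|W|\ge\beta n$ and $|\mathcal P|\le\xi w$. Let $R$ be $(p,\xi)$-typical into $W$. Then there is a random completion of $\mathcal P$ in $R$ such that, for every $k$-set $e$,*
$$\Pr(e\text{ is a new edge})\le K\Big(\mathbf 1_{e\subseteq W}\,w^{1-k}+\sum_T\ \sum_{\emptyset\ne S\subseteq T\cap e}w^{|S|-k}\Big),\tag{3}$$
*where $T$ runs over the ends of the paths in $\mathcal P$.*

*Proof.* Put $q=p^k$.

*The skeleton.* Place the paths one after another on a circle of $n$ positions, each followed by a gap of $k-1$ empty positions. Lengthen the last gap by at most $k-1$ so that the remaining interval has $(t-1)k+1$ positions for some integer $t$. The gaps have at most $2k\xi w$ positions in total, and $t\ge w/(2k)$.

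Fill the gap positions in turn. Each time, choose uniformly an unused vertex of $W$ for which all windows completed at that moment lie in $R$. At most $k$ windows are completed, so there are at least $qw/2$ choices.

Let $W'$ be the set of vertices still unused. Call positions $1,k+1,\dots,(t-1)k+1$ of the remaining interval *slots*. Every window meeting this interval contains exactly one slot. Place $W'$ on the interval uniformly at random, and then remove the set $U$ of vertices that landed in slots.

Say that $v$ *fits* a slot if putting $v$ there makes all $k$ windows through it edges of $R$. Whp the following hold.

1. Any $j\le2k$ distinct $(k-1)$-sets have $(p^j\pm4k\xi)t$ common $R$-neighbours in $U$.
2. Every $v\in W'$ fits at least $qt/2$ slots.

The first follows from Chernoff's bound, since $U$ is a uniform $t$-subset of $W'$. For the second, fix $v$ and a slot other than the first or last. Reveal its $2k-2$ surrounding vertices from left to right. The first $k-2$ need only differ from $v$. Each of the other $k$ must be a neighbour of the set formed by $v$ and the preceding $k-2$ revealed vertices. So $v$ fits with probability at least $(1-o(1))(p-4k\xi)^k\ge3q/4$. A transposition changes the number of slots that $v$ fits by at most $4$, so bounded differences applies.

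Condition the placement of $W'$ on these two properties. This at most doubles any probability.

*The matching.* Let $\Gamma$ be the bipartite graph joining each slot to the vertices of $U$ that fit it. Its minimum degree is at least $qt/2$. Each slot has degree $(q\pm4k\xi)t$, and two slots that are not cyclically consecutive have $(q^2\pm4k\xi)t$ common neighbours. Expanding the square gives, for every set $I$ of slots,
$$\sum_{v\in U}\big(|N_\Gamma(v)\cap I|-q|I|\big)^2\le16k\xi t^3.$$
By Cauchy–Schwarz, for $U'\subseteq U$,
$$|I|,|U'|\ge qt/4\quad\Longrightarrow\quad e_\Gamma(I,U')\ge q^3t^2/20.\tag{4}$$
If $I$ violated Hall's condition, the minimum degree would force both $I$ and $U\setminus N_\Gamma(I)$ to have size at least $qt/2$, contradicting (4). So $\Gamma$ has a perfect matching. Fill the slots using a uniformly random perfect matching $M$. This gives a completion.

*The probability bound.* Let $M_0\cup\{xv\}$ be a matching of at most $k$ edges, where $x$ is a slot and $xv\notin M_0$. Suppose $M$ contains it. By (4), there are at least $q^3t^2/40$ edges $x'v'\in\Gamma\setminus M$, disjoint from $M_0\cup\{xv\}$, with $M(x')\in N_\Gamma(x)$ and $M^{-1}(v')\in N_\Gamma(v)$.

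For each such edge, rematch $x$ to $M(x')$, $x'$ to $v'$, and $M^{-1}(v')$ to $v$. The result is a perfect matching containing $M_0$. Together with its edge $x'v'$ it determines $M$, so it arises at most $t$ times. Hence
$$\Pr(xv\in M\mid M_0\subseteq M)\le40/(q^3t).$$

Combining the three random stages, any $j\le k$ given positions outside the paths receive given vertices with probability at most $K'w^{-j}$, where $K'=K'(k,p)$.

At most $w$ windows avoid all the paths. Any other new edge meets exactly one path, in a nonempty subset $S$ of an end, and each such $S$ corresponds to at most $k$ windows. Summing over these windows and the orderings of $e$ gives (3). ∎

**Lemma 4.** *Let $\xi\ll p$ and $\beta\in(0,1]$. Consider at most $n^k$ path systems $\mathcal P_i$, with free sets $W_i$ of sizes $w_i\ge\beta n$. Suppose that*

*(a) $R$ is $(p,\xi)$-typical into $W_i$, and $|\mathcal P_i|\le\xi w_i$, for each $i$;*

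*(b) $\sum_{i:\,e\subseteq W_i}w_i^{1-k}\le\xi$ for every $k$-set $e$;*

*(c) the family of all ends of all the paths is $\xi\beta^k$-sparse.*

*Then the systems have completions in $R$ whose sets of new edges are pairwise disjoint and have union $F$ with $\Delta(F)\le\sqrt\xi\,n$.*

*Proof.* Complete the systems in turn, and let $F$ be the set of new edges used so far. Continue as long as
$$|N_F(S)\cap Z|\le\sqrt\xi\,|Z|\quad\text{for all }(k-1)\text{-sets }S\text{ and all }Z\in\{V,W_1,W_2,\dots\}.\tag{5}$$
Under (5), $R\setminus F$ is $(p,\xi^{1/5})$-typical into every $W_i$. So we can choose the next completion in $R\setminus F$ by Lemma 3.

By (b) and (c), the bounds (3) for a fixed $e$ sum over all $i$ to at most $K(1+2^k)\xi\le\sqrt\xi/2$. Thus the conditional expected increments of $|N_F(S)\cap Z|$ sum to at most $\sqrt\xi|Z|/2$. Each increment is at most $2$. By (2) and a union bound, whp (5) never fails. ∎

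**Lemma 5.** *Let $\varepsilon,\gamma\ll\eta,p,1/c$, and let $R$ be $(p,\varepsilon)$-typical. Consider path systems whose vertex sets have size at most $c$ and form a $\gamma$-sparse family. They can be partitioned into classes of pairwise vertex-disjoint systems, and the union of each class can be completed in $R$, so that the sets of new edges are pairwise disjoint and have union $F$ with $\Delta(F)\le\eta n$.*

*Proof.* Each vertex set meets at most $c\gamma n^{k-1}$ members of the family, including itself. Greedy colouring therefore gives at most that many classes of disjoint systems. Split these into nonempty classes of at most $\sqrt\gamma\,n$ systems each. As there are at most $\gamma n^k$ systems, at most $2\sqrt\gamma\,n^{k-1}$ classes are needed.

Choose $\xi$ with $\varepsilon,\gamma\ll\xi\ll\eta,p,1/c$, and apply Lemma 4 with $\beta=1/2$. Each class uses at most $c\sqrt\gamma\,n$ vertices, so (a) follows from (1). The sum in (b) is at most $2^k\sqrt\gamma$. The ends form a $2c\gamma$-sparse family, which gives (c). ∎

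## 4. Absorbing into short cycles

We build our gadgets on *auxiliary* vertices outside $V$, and then embed them with the following lemma.

**Lemma 6.** *Let $\varepsilon,\gamma\ll d,1/c$, and let $G$ be $(d,\varepsilon)$-typical. Let $Y$ be a finite set disjoint from $V$. Let $\mathcal B$ be a $\gamma$-sparse family of subsets of $V\cup Y$, each of size at most $c$, with every $y\in Y$ in at most $c$ members. Let $\mathcal T$ consist of the $k$-sets that meet $Y$ and lie in a member of $\mathcal B$. Then there is a map $\phi:V\cup Y\to V$, equal to the identity on $V$, such that*

- *$\phi$ is injective on each $B\in\mathcal B$, and $(\phi(B))_{B\in\mathcal B}$ is $\sqrt\gamma$-sparse;*
- *$\phi$ maps the members of $\mathcal T$ to distinct edges of $G$, and $\Delta(\phi(\mathcal T))\le\sqrt\gamma\,n$.*

*Proof.* Put $h=c2^c$ and $\rho=d^h/2$. Call two vertices *close* if they lie in the same member of $\mathcal B$, or in two members sharing a vertex of $Y$. Each $y\in Y$ is close to at most $c^4$ vertices.

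Regard $V$ as already placed, and place the vertices of $Y$ in turn. A choice of $\phi(y)$ is *legal* if it differs from the images of all placed vertices close to $y$, and each $e\in\mathcal T$ completed by $y$ maps to an unused edge of $G$. There are at most $h$ such sets $e$. Their vertices are pairwise close, so their images are distinct. If there are fewer than $\rho n$ legal choices, stop. Otherwise choose one uniformly.

Any $j$ given vertices of $Y$ are placed on given images with probability at most $(\rho n)^{-j}$. Partition $\mathcal B$ greedily into $c^2$ classes, in each of which the sets $B\cap Y$ are pairwise disjoint.

Fix $S\subseteq V$ with $|S|\le k-1$. Let $E_B$ be the event that the image of the placed part of $B$ contains $S$. Within each class these events satisfy the product condition for (2), with $q_B=(c/(\rho n))^{|S\setminus B|}$. Moreover,
$$\sum_Bq_B\le\sum_{S'\subseteq S}\gamma n^{k-|S'|}\Big(\frac c{\rho n}\Big)^{|S|-|S'|}\le(1+c/\rho)^k\gamma n^{k-|S|}.$$
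So whp the images of the placed parts form a $K\gamma$-sparse family, where $K=2c^2(1+c/\rho)^k$.

In that event the used edges have maximum codegree at most $cK\gamma n\le\sqrt\gamma\,n$. Every step then had at least $(d^h-\varepsilon-h\sqrt\gamma)n-c^4\ge\rho n$ legal choices, so the process did not stop. ∎

Call a cycle *short* if its length lies in $[2k,4k)$.

**Lemma 7.** *Let $\varepsilon,\gamma\ll\eta,d$. Let $G$ be $(d,\varepsilon)$-typical, and let $X$ be a $k$-graph on $V$, edge-disjoint from $G$, with $\Delta(X)\le\gamma n$. Then there are $A_0\subseteq G$ with $\Delta(A_0)\le\eta n$, and a set $\mathcal C$ of short cycles whose vertex sets form an $\eta$-sparse family, such that $L\cup A_0$ decomposes into members of $\mathcal C$ for every divisible $L\subseteq X$.*

*Proof.* We first reduce to divisible pieces of bounded size.

*Bags and links.* Take one *bag* for each edge of $X$, equal to that edge. For all $a,b\in V$ with $b\ge a+2$, take a further bag $\{a,\lfloor(a+b)/2\rfloor,b\}$. Bags with different origins count as different, even if they are equal as sets. Each pair lies in at most five of the added triples. Since $k\ge3$, the bags form a $2\gamma$-sparse family.

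For each pair $a<b$, list the bags containing it, and join consecutive bags in the list by a *link* labelled $ab$. Each bag meets at most $k(k-1)$ links.

Give each link labelled $ab$ its own $k$ *coins*. To make a coin, take a cycle of length $2k$ on $b$ and $2k-1$ fresh auxiliary vertices, and replace $b$ by $a$ in one edge through $b$. Modulo $k$, the degree vector of a coin is $\mathbf 1_a-\mathbf 1_b$.

**Claim.** *Let $L\subseteq X$ be divisible. The coins of each link can be shared between its two bags so that, for every bag $t$, the following $k$-graph $D_t$ is divisible: the union of the coins given to $t$, together with the edge $t$ if this bag comes from $L$.*

Work modulo $k$. We first find coefficients $\lambda(t,ab)$, for the pairs $a<b$ in each bag $t$, such that

(i) $\sum_{ab\subseteq t}\lambda(t,ab)(\mathbf 1_a-\mathbf 1_b)$ equals $-\mathbf 1_t$ if $t$ comes from $L$, and $0$ otherwise;

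(ii) $\Lambda(ab):=\sum_{t\supseteq ab}\lambda(t,ab)=0$ for every pair $ab$.

We can achieve (i), because the indicator vector of an edge has coordinate sum $k\equiv0$.

Now process the pairs with $b-a\ge2$ in decreasing order of $b-a$. Let $t=\{a,z,b\}$ be the triple added for $ab$. Subtract the current value of $\Lambda(ab)$ from $\lambda(t,ab)$, and add that value to $\lambda(t,az)$ and $\lambda(t,zb)$. This preserves (i), makes $\Lambda(ab)=0$, and otherwise affects only shorter pairs.

At the end, sum (i) over all bags. Since $L$ is divisible, we get
$$\sum_{a<n}\Lambda(a,a+1)(\mathbf 1_a-\mathbf 1_{a+1})=0.$$
Reading coordinates $1,2,\dots$ in turn shows that the remaining values of $\Lambda$ vanish. This proves (ii).

Let $t_1,\dots,t_s$ be the list of bags for $ab$. From the link $t_it_{i+1}$, give $\sum_{j\le i}\lambda(t_j,ab)\bmod k$ coins to $t_i$ and the rest to $t_{i+1}$. Using (ii) for the last bag, every $t_i$ receives $\lambda(t_i,ab)$ coins labelled $ab$, modulo $k$. The claim now follows from (i).

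*Local absorbers.* Choose constants $u\equiv m\equiv1\pmod{k(k-1)}$, depending only on $k$, with $u$ large and $m$ large compared with $u$. For each bag $t$, let $U_t$ consist of $t$ and all vertices of the coins on its links, padded with fresh auxiliary vertices to size $u$. Add further fresh auxiliary vertices to obtain a set $W_t$ of size $m$. Let $Q_t$ consist of the $k$-subsets of $W_t$ not contained in $U_t$.

Both $\binom{u-1}{k-1}$ and $\binom{m-1}{k-1}$ are multiples of $k$, so $Q_t$ is divisible. For any divisible $k$-graph $D$ on $U_t$, the union $D\cup Q_t$ decomposes into short cycles. Indeed, remove one short cycle inside $W_t\setminus U_t$ to make the number of edges a multiple of $2k$. The minimum codegree is still at least $m-u-k-2$, so Theorem A applies.

Let $A^*$ be the union of all coins and all $Q_t$. These are edge-disjoint, and every edge of $A^*$ contains an auxiliary vertex. By the claim, for each divisible $L\subseteq X$, the $k$-graph $L\cup A^*$ decomposes into short cycles, each inside some $W_t$.

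We have $W_t\cap V=t$, and each auxiliary vertex lies in at most two sets $W_t$. Apply Lemma 6 to the family $(W_t)$, and put $A_0=\phi(A^*)$. Let $\mathcal C$ consist of the images of all short cycles of $X\cup A^*$ that lie inside a single $W_t$.

The number of these cycles for each $t$ is bounded in terms of $k$, so their vertex sets form an $\eta$-sparse family. Since $\phi$ is injective on each $W_t$ and on the edge set $X\cup A^*$, it carries the decompositions above to the required ones. ∎

## 5. Absorbing into Hamilton cycles

**Lemma 8.** *Let $\varepsilon,\gamma\ll\eta,d$. Let $G$ be $(d,\varepsilon)$-typical, and let $X\subseteq G$ satisfy $\Delta(X)\le\gamma n$. Then there is $A\subseteq G\setminus X$ with $\Delta(A)\le\eta n$ such that $A\cup L$ decomposes into Hamilton cycles for every balanced $L\subseteq X$. In particular, taking $L=\emptyset$, the $k$-graph $A$ is balanced.*

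*Proof.* Choose $\varepsilon,\gamma\ll\gamma_1\ll\gamma_2\ll\gamma_3\ll\eta,d$. By (1), the unused part of $G$ remains sufficiently typical for each application below.

**Step 1: fixing the degree of the leftover.** Put $r=\lfloor\gamma n^{k-1}\rfloor$. Apply Lemma 5 in $G\setminus X$ to $r$ copies of the same one-vertex path system. Each class contains just one copy, so we obtain edge-disjoint Hamilton cycles $H_1,\dots,H_r$. Their union $X'$ with $X$ satisfies $\Delta(X')\le\gamma_1n$.

Call $L\subseteq X'$ *admissible* if it is $kr$-regular on $V$. For example, $L^*=H_1\cup\dots\cup H_r$ is admissible. We will construct $A'\subseteq G\setminus X'$, with $\Delta(A')\le\eta n/2$, such that $A'\cup L$ decomposes into Hamilton cycles for every admissible $L$.

Then $A=A'\cup L^*$ proves the lemma. Indeed, a balanced $L\subseteq X$ has degree $kj$ with $j\le r$. So $L\cup H_1\cup\dots\cup H_{r-j}$ is admissible, and the other $H_i$ can be used unchanged.

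**Step 2: a bipartite graph for each vertex.** Apply Lemma 7 to $G\setminus X'$ and $X'$, with $\gamma_2$ in place of $\eta$, to obtain $A_0$ and $\mathcal C$. For each admissible $L$, fix a decomposition $\mathcal D(L)\subseteq\mathcal C$ of $L\cup A_0$.

Let $\mathcal C_v$ be the set of cycles in $\mathcal C$ through $v$. Every cycle is $k$-regular on its vertex set, so
$$s_v:=|\mathcal C_v\setminus\mathcal D(L)|=|\mathcal C_v|-r-d_{A_0}(v)/k$$
does not depend on $L$.

Take the graph of Theorem D with $h=\max(|\mathcal C_v|,h_0)$, and identify $\mathcal C_v$ with a subset of $Z$. Let $J_v$ consist of $Y$ and $h-s_v$ vertices of $Z\setminus\mathcal C_v$. Delete the other vertices of $Z\setminus\mathcal C_v$. We obtain a bipartite graph $\Gamma_v$ with parts $\Sigma_v$ and $\mathcal C_v\cup J_v$, where $|J_v|\le3\gamma_2n^{k-1}$, such that
$$\Sigma_v\text{ has a perfect matching with }(\mathcal C_v\setminus\mathcal D(L))\cup J_v\quad\text{for every admissible }L.\tag{6}$$
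Take all the sets $\Sigma_v$ and $J_v$ to be disjoint. The elements of $\Sigma_v$ are called *switches*. Each has degree between $1$ and $100$.

**Step 3: the skeleton.** Write each $C\in\mathcal C$ cyclically as $aPbQ$, where $a$ and $b$ are sequences of $k-1$ vertices and $P,Q$ are nonempty. Take a sequence $y$ of $k-1$ fresh auxiliary vertices. Create two *sites*, each with two alternative paths:

| Site | Off-path | On-path | Vertices owned |
|---|---|---|---|
| $(C,1)$ | $ay$ | $aPby$ | those of $Pb$ |
| $(C,2)$ | $by$ | $bQay$ | those of $Qa$ |

Thus a site *owns* the vertices that are on its on-path but not on its off-path. Write $E(\cdot)$ for the set of windows. Since $a$ and $b$ each have $k-1$ vertices,
$$E(aPby)\sqcup E(bQay)=E(C)\sqcup E(ay)\sqcup E(by).\tag{7}$$

Each vertex $v$ of $C$ is owned by exactly one of the two sites. In $\Gamma_v$, identify $C$ with that site. Also regard every element of $J_v$ as a site that owns only $v$ and has no on-path or off-path. Now $\Gamma_v$ is a bipartite graph between $\Sigma_v$ and the sites owning $v$.

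Let $\sigma\in\Sigma_v$ be a switch of degree $g$. Take fresh auxiliary vertices forming two $(k-1)$-sequences $x,z$ and a set $I$ of size $q$, where $q=q(k)$ is large. Give $\sigma$ exactly $g$ paths that start with $x$, finish with $z$, and have pairwise disjoint sets of windows. One of them, the *special path*, has interior vertex set $I\cup\{v\}$. The others have interior vertex set $I$.

To see that such paths exist, order their interiors independently and uniformly. Two paths share a window inside their interiors with probability $O_k(q^{2-k})$. They share a window meeting $x$ or $z$ with probability $O_k(1/q)$. Since $k\ge3$ and $g\le100$, a suitable choice exists for large $q$.

The *gadget edges* are the windows of all off-paths and all switch paths. They are distinct, and each contains an auxiliary vertex.

For a site $\tau$, let $B_\tau$ consist of the vertices of its on-path (or just $v$, if $\tau\in J_v$), together with the auxiliary vertices of all switches adjacent to $\tau$. These sets have size bounded in terms of $k$, and each auxiliary vertex lies in at most $100$ of them. The set $B_\tau\cap V$ is $V(C)$ or $\{v\}$, respectively. Hence the family $(B_\tau)$ is $5\gamma_2$-sparse.

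**Step 4: filling the skeleton.** For admissible $L$, define a path system $\mathcal Q_\tau(L)$ at each site as follows.

- The sites $(C,1)$ and $(C,2)$ receive their on-paths if $C\in\mathcal D(L)$, and their off-paths otherwise.
- For each $v$, choose a matching as in (6). Each switch gives its special path to its matched site, and distributes its other paths bijectively among its other neighbours.

These systems have three properties.

(S1) *The paths of $\mathcal Q_\tau(L)$ are vertex-disjoint and cover exactly $B_\tau$.* This is clear for the vertices that $\tau$ does not own. Suppose $\tau$ owns $v$. If $\tau$ received its on-path, then that path contains $v$ and $\tau$ is unmatched in $\Gamma_v$. Otherwise $\tau$ is matched in $\Gamma_v$, and receives $v$ from exactly one switch.

(S2) *As $L$ varies, the paths at $\tau$ correspond bijectively, keeping their initial and final $(k-1)$-sequences.* This is immediate from the construction.

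(S3) *Over all sites, the windows of the paths use each gadget edge and each edge of $L\cup A_0$ exactly once, and use nothing else.* This follows from (7), since each switch path is assigned exactly once.

**Step 5: embedding and completing.** Apply Lemma 6 to $(B_\tau)$ in $G\setminus(X'\cup A_0)$. Let $A_1$ be the image of the gadget edges. Then $\Delta(A_1)\le\gamma_3n$, the family $(\phi(B_\tau))$ is $\gamma_3$-sparse, and (S1)–(S3) hold for the images.

Apply Lemma 5 to the systems $\phi(\mathcal Q_\tau(L^*))$ in $G\setminus(X'\cup A_0\cup A_1)$. This gives Hamilton cycles whose new edges form a $k$-graph $A_2$ with $\Delta(A_2)\le\eta n/4$. Put $A'=A_0\cup A_1\cup A_2$, so that $\Delta(A')\le\eta n/2$.

Now let $L$ be admissible. In these Hamilton cycles, replace each path of $\phi(\mathcal Q_\tau(L^*))$ by the corresponding path of $\phi(\mathcal Q_\tau(L))$. By (S1), each resulting cyclic sequence still contains every vertex exactly once. A window not contained in a path meets that path only within an end, so by (S2) the new edges are unchanged. By (S3), the resulting Hamilton cycles decompose $A'\cup L$. ∎

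## 6. Proofs of the main results

### The tight case

Choose
$$1/m\ll\beta\ll\varepsilon\ll p\ll d,$$
and let $G$ be balanced and $(d,\varepsilon)$-typical. We show that $G$ decomposes into tight Hamilton cycles.

**Reserve and absorber.** Put each edge of $G$ into $X$ independently with probability $p$. By Chernoff's bound, we may fix $X$ so that it is $(pd,2\varepsilon)$-typical, $\Delta(X)\le2pn$, and $d_X(v)=(1+o(1))p\,d_G(v)$ for all $v$.

Take $A$ from Lemma 8 with $\gamma=2p$ and $\eta=d^2/10$, and put $G'=G\setminus(X\cup A)$. Any two $(k-1)$-sets have at least $d^2n/2$ common neighbours in $G'$. Since $G$ and $A$ are regular, there is an integer $N\le n^{k-1}$, with $N=\Theta(n^{k-1})$, such that $d_{G'}(v)=(1+o(1))kN$ for all $v$.

**Weighted paths.** Apply Theorem B to $G'$. Fix a cyclic ordering of each cycle of length $m$, and divide its weight equally among its $m$ rotations, viewed as paths on $m$ vertices. We obtain path weights $\omega(P)=O(n^{k-m})$ with these properties:

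- The paths having a given edge of $G'$ as a window have total weight $1-(k-1)/m$.
- Those having it as their first window have total weight $1/m$, and likewise for the last window.
- The paths through $v$ have total weight $d_{G'}(v)/k=(1+o(1))N$.

Choose $W_1,\dots,W_N\subseteq V$ by putting each vertex in each set independently with probability $\beta$. Whp the following hold, and we fix such a choice.

(W1) $|W_i|=(1+o(1))\beta n$, and $X$ is $(pd,3\varepsilon)$-typical into $W_i$.

(W2) Each $k$-set lies in $(1+o(1))\beta^kN$ of the sets $W_i$. Each $m$-set is disjoint from $(1+o(1))(1-\beta)^mN$ of them.

(W3) For $v\notin W_i$, the paths through $v$ that avoid $W_i$ have total weight $(1+o(1))(1-\beta)^{m-1}N$.

The first two follow from Chernoff's bound. For (W3), condition on $v\notin W_i$ and use bounded differences. The mean is $\Theta(n^{k-1})$, and changing the membership of one other vertex changes the total by $O(n^{k-2})$.

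**Packing the paths.** Define an auxiliary hypergraph whose vertices are the edges of $G'$ and the pairs $(i,v)$ with $v\notin W_i$. For each $i$ and each weighted path $P$ avoiding $W_i$, include the hyperedge $E(P)\cup(\{i\}\times V(P))$ with weight
$$x(i,P)=\frac{\theta\,\omega(P)}{(1-\beta)^{m-1}N}=O(n^{1-m}).$$

By (W3), we can choose $\theta=1-o(1)$ so that every pair $(i,v)$ has weighted degree between $1-o(1)$ and $1$. By (W2), $\sum_ix(i,P)=(1-\beta+o(1))\omega(P)$. So each edge of $G'$ has weighted degree
$$(1-\beta)\big(1-(k-1)/m\big)+o(1)<1.$$

All weighted codegrees are $O(1/n)$. Indeed, two edges of $G'$ lie in $O(Nn^{m-k-1})$ common hyperedges. Any other two vertices of the auxiliary hypergraph fix $i$ and at least two vertices of $P$, so they lie in $O(n^{m-2})$ common hyperedges.

Apply Theorem C with the following functions of $(i,P)$. Each has weighted total $\Omega(n)$.

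1. For each $(k-1)$-set $S$, the number of windows of $P$ containing $S$.
2. For each $j\le N$, the indicator that $i=j$.
3. For each $v\in V$, the indicator that $v\in V(P)$.
4. For each $(k-1)$-set $S$, the indicator that the first window of $P$ contains $S$, and likewise for the last window.

For each $i$, the matching gives vertex-disjoint paths in $V\setminus W_i$. No edge of $G'$ is used twice overall. Let $Z_i$ be the set of vertices of $V\setminus W_i$ missed by the paths with index $i$, and let $L_0$ be the set of unused edges of $G'$. The four types of functions give, respectively:

1. $\Delta(L_0)\le2\beta n$.
2. $|Z_i|=o(n)$ for all $i$.
3. Each vertex lies in $o(n^{k-1})$ of the sets $Z_i$.
4. The first windows form a $k$-graph of maximum codegree at most $n/m$, and so do the last windows.

**Completing the paths.** Let $\mathcal P_i$ consist of the paths with index $i$, together with a one-vertex path for each vertex of $Z_i$. Its free set is exactly $W_i$, and $|\mathcal P_i|\le2n/m$. By items 3 and 4, the family of all ends is $(3/m)$-sparse. By (W1) and (W2), every $k$-set $e$ satisfies
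$$\sum_{i:\,e\subseteq W_i}|W_i|^{1-k}=(1+o(1))\beta^kN(\beta n)^{1-k}\le2\beta.$$

Thus Lemma 4 applies with $R=X$, density $pd$, $\xi=3\varepsilon$, and $\beta/2$ in place of $\beta$. We obtain $N$ Hamilton cycles decomposing $(G'\setminus L_0)\cup F$, where $F\subseteq X$ and $\Delta(F)\le\sqrt{3\varepsilon}\,n$.

**Covering and absorbing.** By (1), $X\setminus F$ is $(pd,2(3\varepsilon)^{1/4})$-typical. Order each edge of $L_0$ arbitrarily and regard it as a one-path system. These systems form a $2\beta$-sparse family. Lemma 5 gives edge-disjoint Hamilton cycles in $L_0\cup(X\setminus F)$ that cover $L_0$.

The edges of $G\setminus A$ still unused form a $k$-graph $L\subseteq X$. It is balanced, because $G$, $A$ and all the removed Hamilton cycles are balanced. By Lemma 8, $A\cup L$ decomposes into Hamilton cycles. This completes the tight case.

### Proof of Theorem 1

Choose $\varepsilon$ small enough that the tight case applies to $(d,2\varepsilon)$-typical $k$-graphs. Put $s=k-\ell$ and $g=\gcd(k,s)$, and let $D$ be the degree of $G$. Since $n/s$ divides $|G|=Dn/k$, we have $(k/g)\mid D$. Write
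$$D=ak+b(k/g),\qquad0\le b<g.$$

By Lemma 3 applied to a one-vertex path, $G$ contains a tight Hamilton cycle. Index its windows in order by $\mathbb Z_n$. The windows in one residue class modulo $g$ form a $(k/g)$-regular $k$-graph, which is an edge-disjoint union of $s/g$ Hamilton $\ell$-cycles.

Remove $b$ such classes from $G$. The removed $k$-graph has maximum codegree at most $2$. So the remainder is $(d,2\varepsilon)$-typical by (1), and it is $ak$-regular. It therefore decomposes into $a$ tight Hamilton cycles. Each of these splits into $s$ Hamilton $\ell$-cycles, one for each residue class of windows modulo $s$. ∎

### Proof of Corollary 2

The case $k=2$ is classical. For $k\ge3$ and large $n$, the $k$-graph $K_n^{(k)}$ is regular and $(1,\varepsilon)$-typical. Theorem 1 therefore gives the Kühn–Osthus conjecture. Its case $\ell=k-1$ is the Bailey–Stevens conjecture for large $n$.

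Now put $g=\gcd(n,k)$. The multiples of $k$ in $\mathbb Z_n$ are the multiples of $g$, so wreaths are exactly Hamilton $(k-g)$-cycles. The identity
$$\frac kg\binom nk=\frac ng\binom{n-1}{k-1}$$
shows that $n/g$ divides $\binom nk$. Hence Theorem 1 gives a decomposition into wreaths.

In this application, the proof of Theorem 1 removes only $bn/g<n$ edges and decomposes the rest into tight Hamilton cycles. Their number is therefore $\lfloor\binom nk/n\rfloor$. ∎
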